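\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{structure}{Structure of the article and outline of the proof}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hh}{\mathbb H}
\newcommand{\B}{\mathcal B}
\newcommand{\Nn}{\mathcal N}
\newcommand{\s}{\underline s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Landing hairs of real transcendental entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the topological dynamics on the Julia set of every real transcendental entire function that has a bounded, real singular set and uniformly bounded criticality on its Julia set. Nothing is assumed about the singular orbits: they may escape, be recurrent, be dense in intervals or be infinitely renormalizable, and there may be infinitely many of them. We show that the Julia set is an explicit finite-to-one quotient of a model built from a function of disjoint type. If the function has finite order, then all its dynamic rays land, and every point of the Julia set is on a ray or is a landing point. This is a transcendental counterpart of the local connectivity theorem for real polynomials.
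\end{abstract}

\maketitle

\section{Introduction}

When the Julia set of a polynomial is connected and locally connected, all external rays land, and the dynamics on the Julia set is a quotient of angle multiplication on the circle. If the critical orbits in the Julia set are finite, local connectivity can be proved with an expanding metric. For real polynomials with real critical points a much deeper statement holds: a connected Julia set is locally connected \emph{whatever the critical orbits do}. This is due to Levin and van Strien \cite{LvS} for one critical point, and to \cite{KSS,CvST} in general.

For a transcendental entire function $f$, let $S(f)$ be the closure of the set of critical and asymptotic values, and $P(f)$ the closure of its forward orbit. The class $\B$ consists of the functions for which $S(f)$ is bounded. If $f$ is a finite composition of functions of finite order in $\B$, then its escaping set $I(f)$ is organized in curves \cite{RRRS}.

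\begin{defn}[Dynamic rays]
An injective curve $\gamma\colon[t_0,\infty)\to I(f)$ is a \emph{ray tail} if every $f^n\circ\gamma$ is injective and tends to infinity, and $f^n\to\infty$ uniformly on $\gamma$. A \emph{dynamic ray} is a maximal injective curve $\gamma\colon(0,\infty)\to I(f)$ all of whose restrictions to intervals $[t,\infty)$ are ray tails. It \emph{lands} if it has a finite limit as $t\to0$.
\end{defn}

The role of the circle is played by the Julia set of $g(z)=f(\lambda z)$, with $\lambda$ small. Semiconjugacies from $J(g)$ onto $J(f)$ were constructed for hyperbolic functions by Rempe \cite{R09}, for strongly subhyperbolic ones by Mihaljevi\'c \cite{MB}, and for geometrically finite ones with bounded criticality by Alhamed, Rempe and Sixsmith \cite{ARS}; see also \cite{Sch} and the survey \cite[\S8.8]{BR}. Pardo-Sim\'on \cite{PS} allowed escaping critical values, at which rays split, by doubling $J(g)$. All these theorems rest on an expanding metric, and all require $P(f)\cap J(f)$ to be discrete. In particular, they exclude recurrent critical points. Here we remove every assumption on singular orbits for real functions.

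\begin{defn}[Real functions, uniformly bounded criticality]
We write $\B_\R$ for the set of $f\in\B$ with $f(\R)\subset\R$ and $S(f)\subset\R$. We say that $f$ has \emph{uniformly bounded criticality} if each $a\in J(f)$ is the centre of a disc $D$ such that the components of $f^{-1}(D)$ are mapped properly onto $D$, with bounded degrees.
\end{defn}

This condition involves no iteration. If $S(f)$ is finite, it says that $J(f)$ contains no asymptotic value and that the local degrees on $J(f)$ are bounded, as is assumed in \cite{MB,ARS,PS}.

\begin{thm}[Landing of rays]\label{thm_landing}
Let $f\in\B_\R$ have uniformly bounded criticality, and suppose that $f$ is a finite composition of functions of finite order in $\B$. Then all dynamic rays of $f$ land, and each point of $J(f)$ lies on a dynamic ray or is the landing point of one.
\end{thm}

For example, the theorem applies to $a\cos z+b$ and $a\cosh z+b$ for all real $a\neq0$ and $b$. It applies to all real trigonometric polynomials with real critical values, and to the discriminants of Hill's equations, which usually have infinitely many critical values.

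Theorem \ref{thm_landing} follows from a description of $J(f)$ that needs no growth condition. A \emph{tile} is a component of $f^{-1}(\C\setminus\R)$. An \emph{itinerary of $w\in\C$} is a sequence of tiles $\s=(t_n)_{n\ge0}$ with $t_{n+1}\subset f(t_n)$ and $f^n(w)\in\overline{t_n}$ for all $n$. For a small $\lambda>0$, fixed in \S\ref{sec_model}, we define the \emph{model space}
\[
J(g)_\pm=\{(z,\s): z\in J(g),\ t_{n+1}\subset f(t_n)\text{ and }\lambda g^n(z)\in\overline{t_n}\text{ for all }n\}.
\]
It carries the product topology, the set of tiles being discrete, and the map $\tilde g(z,\s)=(g(z),\sigma\s)$, where $\sigma$ is the shift. This is $J(g)$ cut open along the preimages of $\R$. So, in contrast with \cite{PS}, we double only the points whose orbits meet $\R$.

\begin{thm}[Semiconjugacy to the model space]\label{thm_model}
Let $f\in\B_\R$ have uniformly bounded criticality. Then there is a continuous surjection $\varphi\colon J(g)_\pm\to J(f)$ with $f\circ\varphi=\varphi\circ\tilde g$ and the following properties.
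\begin{enumerate}[label=(\alph*)]
\item The point $\varphi(z,\s)$ has itinerary $\s$, and its distance from $z$ in the metric $|dz|/\max(1,|z|)$ is bounded. In particular, it escapes if and only if $z\in I(g)$.
\item A point $w\in J(f)$ has one preimage under $\varphi$ if its orbit avoids $\R$, and otherwise has $2\prod_{j\ge0}\deg(f,f^j(w))$ preimages. This number is bounded independently of $w$.
\end{enumerate}
\end{thm}

The exclusion of asymptotic values cannot be avoided; compare \cite{R07}.

\begin{cor}[A criterion for the existence of the model]\label{cor_iff}
Let $f\in\B_\R$ have finitely many singular values and bounded local degrees on $J(f)$. A semiconjugacy as in Theorem \ref{thm_model} exists if and only if $J(f)$ contains no asymptotic value.
\end{cor}

Our substitute for an expanding metric is backward stability, a notion studied for polynomials in \cite{Lev,BO}. We call $p\in J(f)$ \emph{stable} if for every $\eps>0$ there is $\delta>0$ such that all components of $f^{-n}(D(p,\delta))$, $n\geq0$, have diameter less than $\eps$ in the metric above.

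\begin{thm}[Backward stability]\label{thm_stable}
Let $f\in\B_\R$ have uniformly bounded criticality. Then every point of $J(f)$ is stable, except for parabolic periodic points, and $f$ has no wandering domains.
\end{thm}

The absence of wandering domains in $\B_\R$ was proved under a different hypothesis in \cite{MR}. Coding by preimages of $\R$ goes back to Devaney and Krych \cite{DK}. We use two deep results, both stated below: the complex bounds of Clark, van Strien and Trejo \cite{CvST}, and the absence of wandering domains with bounded orbits \cite{PRW,DPU}. Reality is essential to our proof. Thus our theorems do not contain the non-real cases of \cite{PS}, and they leave open the case of non-real functions with recurrent singular orbits.

\begin{structure}
In \S\ref{sec_tiles} we show that only three steps of a chain of pullbacks can involve critical points outside a fixed compact interval. This is why infinitely many singular values do no harm. In \S\ref{sec_real} we estimate pullbacks along $\R$. In \S\ref{sec_stable} we prove stability, first at non-recurrent points. A pullback that leaves a neighbourhood of an invariant set does so near such a point, which makes the remaining problem local. Stability shows that an itinerary essentially determines a point. In \S\ref{sec_model} we use this to define $\varphi$ by shadowing, and in \S\ref{sec_rays} we deduce that rays land.
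\end{structure}

\subsection*{Basic notation}
We abbreviate $J(f)$ to $J$. Discs $D(a,r)$ and lengths $|T|$ of intervals are Euclidean, while $\dist$ and $\diam$ refer to the complete metric $|dz|/\max(1,|z|)$. The upper and lower half-planes are $\Hh^\pm$. For an open interval $T$, we put $\C_T=\C\setminus(\R\setminus T)$ and write $\ell_T$ for hyperbolic length in $\C_T$. A \emph{chain} is a sequence $W_0,\dots,W_n$ in which each $W_{j+1}$ is a component of $f^{-1}(W_j)$; its members are \emph{pullbacks} of $W_0$. Pullbacks of intervals are taken in $\R$. Standard facts on Fatou and Julia sets can be found in \cite{Ber}.

\section{Tiles and bounded criticality}\label{sec_tiles}

From now on, $f\in\B_\R$ has uniformly bounded criticality. By \cite{EL}, its Fatou components are simply connected and $I(f)\subset J$. Moreover, we can fix $R\ge5$ such that $D(0,R)$ contains $S(f)$ and meets $J$, and
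\begin{equation}\label{eq_EL}
|f(z)|\ge R\quad\Longrightarrow\quad |z|\ge2\ \text{ and }\ |zf'(z)|\ge2|f(z)|.
\end{equation}
Consequently, each component of $\{x\in\R:|f(x)|\ge R\}$ is a half-line, on which $|f|$ increases outwards at least quadratically. The following observation is known; compare \cite{MR}.

\begin{lemma}[Real orbits]\label{lem_real}
There is $R_1\ge R$ such that $|f(x)|\ge2|x|$ whenever $x\in f^2(\R)$ and $|x|\ge R_1$.
\end{lemma}
\begin{proof}
This is clear if $f$ is bounded at both ends of $\R$, or at neither. Otherwise, we may assume that it is unbounded only at $+\infty$. If $f(x)\to+\infty$ there, then $f(\R)$ is bounded below. If $f(x)\to-\infty$, then $f(\R)$ is bounded above and $f^2(\R)$ is bounded.
\end{proof}

A point of large modulus has at most two real preimages, so $J\not\subset\R$. Since $P(f)\subset\R$, there are no Siegel discs: their boundaries would be real, which would force $J\subset\R$. Each cycle of immediate parabolic basins contains a singular value. Hence parabolic cycles are real, and so are all their attracting directions. A real cycle in $J$ has a real multiplier, so it is repelling or parabolic.

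\begin{lemma}[Pullbacks of bounded degree]\label{lem_deg}
There are $\eta_0>0$ and numbers $\beta(r,D)$, tending to zero with $r$, with the following property. Let $B\neq\C$ be a simply connected domain, and let $f^n\colon B'\to B$ be proper of degree at most $D$. If $W\subset B$ has hyperbolic diameter at most $r$, then every connected $W'\subset B'\cap f^{-n}(W)$ has hyperbolic diameter at most $\beta(r,D)$ in $B'$. If $\diam B\le\eta_0$, then also $\diam W'\le\beta(r,D)$.
\end{lemma}
\begin{proof}
The domain $B'$ is simply connected, so the first claim is a standard property of Blaschke products \cite{CJY}. Fix two cycles of $f$. If $\eta_0$ is small, then $B$ omits one of them, and hence so does $B'$. By Koebe's theorem, the hyperbolic density of $B'$ is then at least a constant times $1/\max(1,|z|)$.
\end{proof}

\begin{lemma}[Three steps]\label{lem_three}
\begin{enumerate}[label=(\alph*)]
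\item For every $\eps>0$ there is $\delta>0$ such that, if $W$ meets $J$ and $\diam W\le\delta$, then the components of $f^{-1}(W)$ have diameter at most $\eps$.
\item There are $\eta,d>0$ with the following property. Let $B_0,\dots,B_n$ be a chain, where $B_0$ is a simply connected domain that meets $J$ and $\diam B_0\le\eta$. If $n\le3$, or if $B_3\cap\R=\emptyset$, then $f^n\colon B_n\to B_0$ is proper of degree at most $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is $r>0$ such that, for all $a\in J$, the components of the preimage of $D(a,r\max(1,|a|))$ are mapped properly, with degrees bounded independently of $a$. For bounded $a$ this follows by compactness, and for large $a$ the disc avoids $S(f)$. Lemma \ref{lem_deg} now gives (a), and applying this three times gives (b) for $n\le3$. If $B_3$ avoids $\R$, then so do its pullbacks. They are simply connected and contain no singular values, so all further steps are conformal.
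\end{proof}

Every tile $t$ lies in $\Hh^+$ or $\Hh^-$, and $f$ maps it conformally onto one of these half-planes. We denote the inverse by $\psi_t$. If $w\in\partial t$, then $t$ contains a sector at $w$ that is mapped onto a half-disc at $f(w)$. So $\psi_t(\zeta)\to w$ as $\zeta\to f(w)$, and in particular
\begin{equation}\label{eq_inj}
f\text{ is injective on }\overline t.
\end{equation}
The map $\psi_t$ extends continuously to real points of modulus at least $R$ and, by Lemma \ref{lem_three}(a), to $J\cap\R$. If $w$ has itinerary $(t_n)$, then the extension of $\psi_{t_0}\circ\dots\circ\psi_{t_{n-1}}$ takes $f^n(w)$ to $w$.

\section{Real pullbacks}\label{sec_real}

We use the following facts on smooth interval maps with non-flat critical points; see \cite{dMvS}. They apply to the bounded real orbits of $f$, since we may alter $f$ outside a large interval.
\begin{itemize}
\item \emph{No wandering intervals:} if the iterates of an interval are pairwise disjoint, then its points converge to a cycle.
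\item \emph{Contraction principle:} if $\inf_n|f^n(I)|=0$, then the points of $I$ converge to a cycle.
\item \emph{Ma\~n\'e's theorem:} a compact invariant set without critical points or non-repelling cycles is hyperbolic.
\end{itemize}
An open interval $T$ is \emph{nice} if the orbit of $\partial T$ avoids $T$. Its pullbacks are then nice, and if two of them meet, the one of higher order is contained in the other. Let $E(T)$ be the set of real points whose orbits meet $T$. Its components are $T$ and the pullbacks of $T$ along orbits up to their first entry into $T$.

In this section we fix a \emph{non-periodic} point $p\in\R$, and constants may depend on $p$. Let $Q$ be a compact interval, symmetric about $0$, that contains $[-R_1,R_1]$, $[p-1,p+1]$ and $f([p-1,p+1])$. By Lemma \ref{lem_real},
\begin{equation}\label{eq_Q}
\text{every point of }f^2(\R)\text{ whose orbit meets }[p-1,p+1]\text{ lies in }Q.
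\end{equation}

\begin{lemma}[Real pullbacks are short]\label{lem_short}
For every $\eps>0$ there is $\delta>0$ such that each pullback of $(p-\delta,p+\delta)$ that meets $Q$ has length less than $\eps$.
\end{lemma}
\begin{proof}
Otherwise $f^{n_k}\to p$ uniformly on some interval. Its orbit is bounded by Lemma \ref{lem_real}, and so $p$ is periodic by the contraction principle.
\end{proof}

Call a real point \emph{simple} if its orbit converges to a cycle or to infinity.

\begin{lemma}[Nice intervals]\label{lem_nice}
Every open interval $I$ contains a simple point whose orbit avoids $p$. Hence $p$ lies in arbitrarily short nice intervals.
\end{lemma}
\begin{proof}
Only countably many orbits meet $p$, so we may assume that $I$ contains no interval of simple points. Then $I$ contains no escaping point, and $f^a(I)$ meets $f^{a+k}(I)$ for some $a\ge2$ and $k\ge1$. So $L=\bigcup_jf^{a+jk}(I)$ is a bounded $f^k$-invariant interval. If a map of a compact interval has only finitely many periodic points, then all its orbits converge to cycles \cite{BC}. Hence $L$ meets infinitely many cycles, and $p$ is mapped to at most one of them. This proves the first claim.

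Now choose such points on both sides of $p$, and let $X$ be the closure of their orbits. Then $p\notin X$, and the component of $\R\setminus X$ containing $p$ is nice.
\end{proof}

\begin{lemma}[Pullbacks of slit planes]\label{lem_slit}
Let $G$ be a bounded open interval, $G'$ a component of $f^{-1}(G)\cap\R$, and $U$ the component of $f^{-1}(\C_G)$ containing $G'$.
\begin{enumerate}[label=(\alph*)]
\item If $f\colon G'\to G$ is a diffeomorphism, then $U\subset\C_{G'}$ and $f\colon U\to\C_G$ is conformal. Hence $\ell_{G'}(L')\le\ell_G(f(L'))$ for intervals $L'\subset G'$.
\item If $G$ is short enough and $G'$ meets $Q$, then either (a) applies, or $G'$ contains exactly one critical point $c$. In the latter case $U\subset\C_{G'}$, and $f\colon U\to\C_G$ is proper of degree $d_c=\deg(f,c)$. There is a measure $\nu$ on $G$ of mass $2\log d_c$, depending only on $G$ and $c$, such that for intervals $L'\subset G'$ and $L\supset f(L')$,
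\[
\ell_{G'}(L')\le\begin{cases}\ell_G(L)+\nu(L)&\text{if }c\notin L',\\ 2(\ell_G(L)+\nu(L))&\text{if }c\in L'.\end{cases}
\]
Moreover, $\nu(L)\to0$ as $\ell_G(L)\to0$, uniformly in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be the component of $f^{-1}(G)$ in $\C$ that contains $G'$. In (a) it equals $G'$. In (b), the local normal form of $f$ shows that it equals $G'$ or is a star centred at a real critical point $c$, with $\Gamma\cap\R=G'$. By \eqref{eq_inj}, $U$ is the union of $\Gamma$ and the two, respectively $2d_c$, adjacent tiles. Tiles avoid $\R$, so $U\subset\C_{G'}$. Now (a) follows from the Schwarz lemma.

In the critical case, $f\colon U\to\C_G$ is $z\mapsto z^{d_c}$ on $\D$ in suitable conformal coordinates, in which $G'$ and $G$ are diameters. The function $h(w)=2\operatorname{artanh}w^{1/d_c}-2\operatorname{artanh}w$ increases continuously from $0$ to $\log d_c$ on $[0,1)$. Let $\nu=|dh|$ on each of the two radii that form $G$. For an interval on one side of $c$, the length in $U$ exceeds the length of its image by exactly the $\nu$-measure of that image. Since $U\subset\C_{G'}$, the estimates follow.
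\end{proof}

An \emph{$m$-nest} is a sequence of nice intervals $T^0\supset\dots\supset T^m\ni p$ such that $\ell_{T^{i-1}}(T^i)\le1$ for $1\le i\le m$, and $f^n(\partial T^m)\cap T^0=\emptyset$ for all $n\ge1$. The next lemma is a form of the macroscopic Koebe principle of van Strien and Vargas \cite{vSV}. We give a short proof for our setting, which borrows from Ye \cite{Ye} the idea of summing a finite defect over disjoint sets.

\begin{lemma}[Small return domains]\label{lem_return}
There are numbers $\kappa_m\to0$ such that, for every $m$-nest with $T^0$ short enough, each first return domain $L$ of $T^m$ satisfies $\ell_{T^m}(L)\le\kappa_m$.
\end{lemma}
\begin{proof}
Let $x\in L$ and $y_j=f^{j+1}(x)$. Write $G^i(y)$ for the component of $E(T^i)$ containing $y$. Fix $i\ge1$, and let $n\geq0$ be minimal with $y_n\in T^i$. For $j\le n$, put $L_j=G^i(y_j)$ and $G_j=G^{i-1}(y_j)$. These intervals meet $Q$ by \eqref{eq_Q}, so they are short. The $L_j$ are pairwise disjoint, because their entry times differ.

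The component of $f^{-1}(G_{j+1})\cap\R$ containing $y_j$ lies in $G_j$, and we apply Lemma \ref{lem_slit} to it. Whenever it contains a given critical point $c$, we have $G_{j+1}=G^{i-1}(f(c))$. So the measure $\nu$ depends only on $c$, and it is evaluated on disjoint intervals. Also, $c$ lies in at most one $L_j$. Hence
\[
\ell_{G^{i-1}(y_0)}(G^i(y_0))\le C:=2^N\Bigl(1+\sum_c2\log d_c\Bigr),
\]
where $c$ runs over the $N$ critical points in a fixed compact real neighbourhood of $Q$.

It follows that the inclusion of $G^i(y_0)$ in $G^{i-1}(y_0)$ contracts hyperbolic lengths by a factor $\theta=\theta(C)<1$. So $G^m(y_0)$ has length at most $C\theta^{m-1}$ in $G^0(y_0)$. Finally, the component of $f^{-1}(G^0(y_0))\cap\R$ containing $x$ avoids $\partial T^m$, and thus lies in $T^m$. One more application of Lemma \ref{lem_slit} completes the proof.
\end{proof}

We now turn to complex pullbacks. Let $T\ni p$ be a short open interval, and let $B$ be a hyperbolic disc of $\C_T$ that is centred on $T$ and meets $J$. Given a chain $B=B_0,\dots,B_n$, let $k$ be the last index for which $B_k$ meets $\R$, and pick $\xi\in B_k\cap\R$. For $0\le j\le\max(k-2,0)$, let $T_j$ be the pullback of $T$ of order $j$ containing $f^{k-j}(\xi)$. We call $(T_j)$ the \emph{real part} of the chain. Let $U_j\supset B_j$ be the component of $f^{-j}(\C_T)$ containing $T_j$.

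\begin{lemma}[Complex pullbacks]\label{lem_complex}
Given $r$ and $N$, there are $C$ and $D$ such that the following hold if $T$ is short enough and $B$ has radius at most $r$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that at most $N$ of $T_1,\dots,T_j$ contain a critical point. Then $f^j\colon U_j\to\C_T$ is proper of degree at most $D$, it has no critical points other than preimages of those just mentioned, and $B_j\subset D(x,C|T_j|)$ for $x\in T_j$.
\item If at most $N$ intervals of the real part contain a critical point, then $f^n\colon B_n\to B$ is proper of degree at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq_Q} and Lemma \ref{lem_short}, the $T_j$ meet $Q$ and are short. Lemma \ref{lem_slit} gives the claims about $U_j$ by induction, and shows that $U_j\subset\C_{T_j}$. By Lemma \ref{lem_deg}, $B_j$ has bounded hyperbolic diameter in $\C_{T_j}$. As it meets $T_j$, this proves (a). In particular, for $j=\max(k-2,0)$, the domain $B_j$ is small and meets $J$. Either $n\le j+3$ or $B_{j+3}$ avoids $\R$, so (b) follows from Lemma \ref{lem_three}(b).
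\end{proof}

\section{Backward stability}\label{sec_stable}

Non-real points of $J$ are stable, by Lemma \ref{lem_deg} with $D=1$. It is also immediate from the definition that
\begin{equation}\label{eq_transfer}
\text{if the closure of the orbit of }p\in J\text{ contains a stable point, then }p\text{ is stable.}
\end{equation}

\subsection*{Non-recurrent points}

\begin{prop}[Nests give stability]\label{prop_nest}
Let $p\in J\cap\R$ be non-periodic. Suppose that, for every $m$, it has $m$-nests with $T^0$ arbitrarily short. Then $p$ is stable.
\end{prop}
\begin{proof}
Let $0<\sigma<1$. Take an $m$-nest with $m$ large and $T^0$ short, and put $T=T^m$. Call a domain \emph{$\sigma$-small} if it meets $J$ and lies in a hyperbolic disc of $\C_T$ of radius $\sigma$ centred on $T$. Let $N$ be as in the proof of Lemma \ref{lem_return}, and let $C,D$ be given by Lemma \ref{lem_complex} for $N$ and $r=1$. We show by induction on $n$ that every pullback $W_n$ of a $\sigma$-small domain has diameter at most $\beta(\sigma',D)$, where $\sigma'$ is the hyperbolic diameter of a disc of radius $\sigma$ inside the concentric disc of radius $1$. Since $\sigma'\to0$ with $\sigma$, this suffices.

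Let $B$ be the concentric disc of radius $1$, and consider the chain $B_0,\dots,B_n$ with $B_n\supset W_n$. If no interval $T_j$, $j\ge1$, of its real part meets $T$, then these intervals are pairwise disjoint. The claim then follows from Lemmas \ref{lem_complex}(b) and \ref{lem_deg}.

Otherwise, let $j\ge1$ be minimal such that $T_j$ meets $T$. Then $T_1,\dots,T_j$ are pairwise disjoint and $T_j$ is a first return domain. So $B_j\subset D(x,C|T_j|)$ for $x\in T_j$, and $\ell_T(T_j)\le\kappa_m$. For large $m$, this makes $B_j$ $\sigma$-small, and we apply the inductive hypothesis to $B_j$.
\end{proof}

\begin{cor}\label{cor_nonrec}
Every non-recurrent point of $J$ is stable, and $f$ has no wandering domains.
\end{cor}
\begin{proof}
Let $p\in J\cap\R$ be non-recurrent. By Lemma \ref{lem_nice}, choose nice intervals $T^0\supset\dots\supset T^{m-1}\ni p$ with $\ell_{T^{i-1}}(T^i)\le1$, such that the orbit of $f(p)$ avoids $\overline{T^0}$. If $f$ mapped an interval with endpoint $p$ into $E(T^0)$, then some $f^n$ with $n\ge1$ would map this interval into $T^0$, and so $f^n(p)\in\overline{T^0}$. Hence there are points $a$ on both sides of $p$, arbitrarily close to it, with $f(a)\notin E(T^0)$. Two of them bound a suitable $T^m$, and Proposition \ref{prop_nest} applies.

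Suppose that $z$ lies in a wandering domain. Its orbit is unbounded, by \cite[Theorem 1.2]{PRW} or \cite{DPU}, and does not tend to infinity, since $I(f)\subset J$. So the orbit leaves some disc $D(0,r)$, $r>R_1$, infinitely often, and therefore accumulates at a finite point $p$ with $|p|\ge r$. This point is a constant limit function on the wandering domain, so it belongs to $J$ and is not stable. But by Lemma \ref{lem_real} it is non-real or non-recurrent, a contradiction.
\end{proof}

\begin{lemma}[Uniform stability]\label{lem_exit}
Let $X\subset J$ be compact, and let $Z\subset f^{-1}(X)$ be a closed set of stable points. For every $\eps>0$ there is $\delta>0$ such that, for all $z\in Z$, the component of $f^{-1}(D(f(z),\delta))$ containing $z$ and all its pullbacks have diameter less than $\eps$.
\end{lemma}
\begin{proof}
For $z$ in a bounded set, this follows from compactness and Lemma \ref{lem_three}(a). For large $z$, let $B_0$ be a disc of fixed small radius about $f(z)$, and consider any chain with $z\in B_1$. As $\diam B_1$ is bounded, all points of $B_1$ are large, while their images are bounded. By Lemma \ref{lem_real}, $B_1$ avoids $f^2(\R)$, so $B_3$ avoids $\R$. Now apply Lemmas \ref{lem_three}(b) and \ref{lem_deg}.
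\end{proof}

\subsection*{Periodic points}
For $p\in J$, let $\Sigma_\delta(p)=D(p,\delta)$, unless $p$ is a parabolic periodic point. In that case we remove from this disc narrow open sectors, of fixed angle, about the attracting directions. For small $\delta$, the set $\Sigma_\delta(p)$ contains $J\cap D(p,\delta)$, and its intersection with each of $\Hh^\pm$ is connected.

\begin{prop}\label{prop_periodic}
Let $p\in J\cap\R$ be periodic. For every $\eps>0$ there is $\delta>0$ such that every connected set that is mapped into $\Sigma_\delta(p)$ by an iterate has diameter less than $\eps$. In particular, repelling periodic points are stable. Moreover, if a bounded orbit in $J$ accumulates at $p$ without meeting its cycle, then its closure contains a non-recurrent point.
\end{prop}
\begin{proof}
Let $X$ be the cycle of $p$. The points of $Z=f^{-1}(X)\setminus X$ are non-recurrent, and thus stable. By linearization or the Leau--Fatou flower theorem, the successive images of $\Sigma_\delta(p)$ under the local inverse branches along $X$ stay within Euclidean distance $C\delta$ of $X$, with $C$ fixed. If a pullback uses any other branch, then at the first such step it lies in a component of $f^{-1}(D(f(z),C\delta))$ containing some $z\in Z$. So Lemma \ref{lem_exit} proves the first claim.

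For the last claim, follow the orbit backwards from a visit to $\Sigma_\delta(p)$. If $\delta$ is small, it cannot follow the local branches all the way to its initial point. So it contains a point outside a fixed neighbourhood of $X$ whose image is within $C\delta$ of $X$. Letting $\delta\to0$, we obtain a point of $Z$.
\end{proof}

\subsection*{Minimal sets}
Let $M\subset J\cap\R$ be an infinite compact minimal set. We first reduce stability on $M$ to a local question. By Lemma \ref{lem_nice}, simple points are dense in $\R$. So are those that are not parabolic periodic points, since each parabolic point is approached by real points of its basin. Hence $M$ has arbitrarily small neighbourhoods $\Nn$ that are finite unions of closed discs whose real boundary points are of this kind. We only consider such neighbourhoods. All points of $J\cap\partial\Nn$ are then non-real, non-recurrent or repelling periodic, and thus stable.

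\begin{lemma}[Localization]\label{lem_local}
Let $p\in M$. Suppose that for every $\eps>0$ there is $\delta>0$ such that $\diam W_n<\eps$ for every chain $W_0=D(p,\delta),W_1,\dots,W_n$ all of whose members meet $\Nn$. Then $p$ is stable.
\end{lemma}
\begin{proof}
The set $Z=\{z\in J\setminus\operatorname{int}\Nn: f^n(z)\in\Nn\text{ for all }n\ge1\}$ is closed. Its points are non-recurrent or lie on $\partial\Nn$, so they are stable. Consider any chain starting with $D(p,\delta)$, and put $z_0=p$. As long as $z_0,\dots,z_{j-1}\in\Nn$, the set $W_{j-1}$ is small. So $f\colon W_j\to W_{j-1}$ is proper, and we can pick $z_j\in W_j$ with $f(z_j)=z_{j-1}$. If $z_j$ is the first of these points outside $\Nn$, then $z_j\in Z$, and Lemma \ref{lem_exit} controls the rest of the chain.
\end{proof}

Let $I$ be a nice interval containing a critical point of $M$. A \emph{child} of $I$ is a pullback of $I$ of order $n\ge1$ that contains a critical point of $M$, and whose image lies in an interval that $f^{n-1}$ maps diffeomorphically onto $I$. We call $M$ \emph{persistent} if it contains a critical point and every such $I$ has only finitely many children.

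\begin{prop}\label{prop_reluctant}
If $M$ is not persistent, then its points are stable.
\end{prop}
\begin{proof}
By \eqref{eq_transfer}, one stable point suffices. If $M$ contains no critical point, it is hyperbolic by Ma\~n\'e's theorem, and Lemma \ref{lem_local} applies for small $\Nn$.

Otherwise, some $I$ has children $I_k$ of orders $n_k\to\infty$, all containing the same critical point $c\in M$. We have $|I_k|\to0$. Indeed, if not, all iterates would be monotone on an interval with endpoint $f(c)$. As there are no wandering intervals, $c$ would then be simple.

We may assume that $f^{n_k}(c)\to y\in M$. Since $M$ is minimal and $I$ is nice, $M$ avoids $\partial I$, so $y\in I$. Choose nice intervals $I=L^0\supset\dots\supset L^m\ni y$ with every $\ell_{L^{i-1}}(L^i)$ small. For large $k$, let $T^i\ni c$ be the pullback of $L^i$ of order $n_k$. By Lemma \ref{lem_slit}, $\ell_{T^{i-1}}(T^i)\le1$.

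For $0<j<n_k$, the pullback of $I$ of order $n_k-j$ that contains $f^j(I_k)$ has no critical point. So it cannot contain $I_k=T^0$, and is therefore disjoint from it. At time $n_k$, the endpoints of $T^m$ arrive on $\partial L^m$. The closure of the orbit of $\partial L^m$ omits $y$, so it is disjoint from $M$, and hence from $I_k$ for large $k$. Thus $(T^i)$ is an $m$-nest, and $c$ is stable by Proposition \ref{prop_nest}.
\end{proof}

In the persistent case we use \cite[Theorems 1.1 and 1.2]{CvST}, in the following form. Their $C^3$ version allows us to alter $f$ outside a large interval, and near $M$ the complex extension is $f$ itself. A \emph{periodic interval} of period $s$ is a closed interval $I$ such that $f^s(I)\subset I$, $f^s(\partial I)\subset\partial I$, and $I,\dots,f^{s-1}(I)$ have disjoint interiors.

\begin{thm}[Complex bounds \cite{CvST}]\label{thm_CvST}
If $M$ is persistent, there are $\rho,C,D>0$ for which one of the following holds. All domains are Jordan domains symmetric in $\R$.
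\begin{enumerate}[label=(\Alph*)]
\item There are arbitrarily short disjoint intervals, one about each critical point of $M$, that are the real traces of disjoint domains $V$ with the following properties. Each branch of the first return map to these intervals that meets $M$ extends to a proper map of degree at most $D$, from a subdomain of one of the domains $V$ onto one of them. Each $V$ lies in a domain $V^+$ with $\operatorname{mod}(V^+\setminus\overline V)\ge\rho$ and $V^+\cap M\subset V$.
\item A critical point $c\in M$ lies in periodic intervals of arbitrarily large period. For each such interval $I$ of large period $s$, the map $f^s|_I$ extends to a polynomial-like map $F\colon U\to U'$ of degree at most $D$ with connected Julia set, where $\operatorname{mod}(U'\setminus\overline U)\ge\rho$ and $U'$ has Euclidean diameter at most $C|I|$.
\end{enumerate}
\end{thm}

In case (B) we also need an annulus free of $M$. Let $K$ be the filled Julia set of $F$.

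\begin{lemma}\label{lem_unbranched}
In case (B), $M\cap F^{-1}(U)\subset K$ for infinitely many periods $s$.
\end{lemma}
\begin{proof}
The \emph{pieces} $M_j=M\cap f^j(I)$, $j\in\mathbb Z/s$, have disjoint convex hulls and are the minimal sets of $f^s$ in $M$. Conversely, any cyclic partition of $M$ into sufficiently many sets with disjoint hulls comes from a periodic interval about $c$; see \cite[\S II.5]{dMvS}. Write $K\cap\R=[a',a]\supset I$. A piece that meets $K$, or is contained in $U$, is contained in $K$.

Suppose that $x\in M_j\cap F^{-1}(U)$ and $x\notin K$. Then $M_j$ lies on one side of $[a',a]$, say the right. On $U\cap(a,\infty)$, the map $F$ has no critical points or fixed points, and it omits $K$. Since $F(x)>a$, it is increasing there, with $F(a)=a$ and
\begin{equation}\label{eq_run}
x<F(x)<F^2(x).
\end{equation}
By \eqref{eq_run}, $M_j$ does not split into two sets with disjoint hulls that are exchanged by $f^s$.

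Next, $L=[a',x]\cup f^j(I)$ is an $f^s$-invariant interval. Let $A_0$ and $A$ be the sets of indices of the pieces that meet $[a',a]$ and $L$, respectively. Then $A=A_0\cup\{j\}$, since any further piece would be contained in $U$. By invariance, $f^i(L)$ meets exactly the pieces indexed by $A+i$. So every translate of $A$ indexes a set of consecutive pieces. The leftmost piece belongs to $A+i$ for $\#A$ values of $i$, and these translates must coincide. As $0\in A$, it follows that $A$ is a subgroup. The same holds for $A_0$. Since $\#A=\#A_0+1$, we get $A=\{0,s/2\}$.

Therefore the sets $M_i\cup M_{i+s/2}$ have disjoint hulls, and they are the pieces for the period $s/2$. Each of them does split into two sets exchanged by $f^{s/2}$. By the conclusion drawn from \eqref{eq_run}, there is no point $x$ as above for the period $s/2$. So for every large period $s$, the claim holds for $s$ or for $s/2$.
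\end{proof}

\begin{cor}\label{cor_boxes}
If $M$ is persistent, there are $r,D>0$ and, for every $\delta>0$, a non-empty finite family of pairs $(T,V)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $T$ is an open interval with $|T|<\delta$ about a critical point $c_T\in M$, and $V$ is a Jordan domain that contains $T\cap M$ and lies in the hyperbolic disc of $\C_T$ of radius $r$ about $c_T$.
\item For every backward orbit $x_0,x_1,\dots$ in $M$ with $x_0\in V$, there is $s\ge1$ such that the pullback of $V$ of order $s$ containing $x_s$ lies in a domain $V'$ of the family and is mapped with degree at most $D$.
\end{enumerate}
One critical point $c\in M$ occurs as some $c_T$ for all $\delta$.
\end{cor}
\begin{proof}
In case (A), take the given domains. For (b), use the first $s\geq1$ for which $x_s$ lies in one of them; it exists by minimality. In case (B), take a large period as in Lemma \ref{lem_unbranched}, and put $V^+=F^{-1}(U)$ and $V=F^{-2}(U)$. Then $V^+\cap M\subset K\subset V$, the annulus $V^+\setminus\overline V$ has modulus at least $\rho/D^2$, and (b) holds with $s$ the period.

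In both cases let $T=V^+\cap\R$. Then $V^+\subset\C_T$, so $V$ has bounded hyperbolic diameter in $\C_T$. In case (B), $T$ is short. In case (A), the Euclidean distance $e$ from $c_T$ to $\partial T$ is small, because $c_T$ is not isolated in $M$. We then replace $T$ by $T\cap(c_T-C'e,c_T+C'e)$, with $C'$ a large constant. This changes the bound on $V$ by a bounded amount.
\end{proof}

\begin{prop}\label{prop_persistent}
If $M$ is persistent, then its points are stable.
\end{prop}
\begin{proof}
Choose $\Nn$ so that all critical points in a neighbourhood of $\Nn$ belong to $M$. Fix $\eps>0$, and take the family of Corollary \ref{cor_boxes} with $\delta$ small. We prove by induction on $n$ that $\diam W_n<\eps$ for every chain $W_0=V,\dots,W_n$ that starts with a domain of the family and whose members meet $\Nn$. The proposition then follows from Lemma \ref{lem_local} and \eqref{eq_transfer}.

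Let $B$ be the hyperbolic disc of $\C_T$ of radius $r+1$ about $c_T$. Consider its chain $B_j\supset W_j$, with real part $(T_j)$ and domains $U_j$. We claim that either the inductive hypothesis applies, or every map $f^j\colon U_j\to\C_T$ has degree at most $D$ and all its critical values in $M$.

Suppose that the latter holds for $j-1$. At most $1+\log_2D$ of $T_1,\dots,T_j$ contain a critical point, so by Lemma \ref{lem_complex}(a) the set $B_j\cup T_j$ is small. It meets $\Nn$. If $T_j$ contains no critical point, there is nothing to prove. Otherwise, this critical point $x_j$ belongs to $M$. Thus all critical values of $f^j\colon U_j\to\C_T$ lie in $T\cap M\subset V$. By the Riemann--Hurwitz formula, $U_j\cap f^{-j}(V)$ is connected. So it equals $W_j$, it contains $x_j$, and $f^j$ has the same degree on $W_j$ as on $U_j$.

Extend the points $x_i=f^{j-i}(x_j)$ to a backward orbit in $M$, and let $s$ be as in Corollary \ref{cor_boxes}(b). If $s\le j$, then $W_s\subset V'$, and the inductive hypothesis applies to the corresponding chain of $V'$. If $s>j$, then the degree on $W_j$ is at most $D$. This proves the claim.

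In the remaining case, Lemma \ref{lem_complex}(b) bounds the degree of $f^n\colon B_n\to B$ independently of $\delta$ and $n$. So $W_n$ has bounded hyperbolic diameter in $B_n$. Suppose that $\diam W_n\ge\eps$ for chains with $\delta$ arbitrarily small. By Koebe's theorem, $B_n$ contains a disc of definite radius centred in $\Nn$. Hence a subsequence of the iterates converges on a fixed disc to a point of $M$. That disc lies in the Fatou set. Its limit is a non-periodic point of $J$, so it lies in a wandering domain, contradicting Corollary \ref{cor_nonrec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stable}]
By Corollary \ref{cor_nonrec} and Proposition \ref{prop_periodic}, it remains to consider a recurrent, non-periodic point $p\in J\cap\R$. Its orbit is bounded by Lemma \ref{lem_real}, so its closure contains a minimal set. Whether this set is finite or infinite, Propositions \ref{prop_periodic}, \ref{prop_reluctant} and \ref{prop_persistent} provide a stable point in the closure of the orbit. Now use \eqref{eq_transfer}.
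\end{proof}

\begin{cor}[Itineraries determine points]\label{cor_itin}
Let $w,w'\in J$ have a common itinerary. If the pairs $(f^n(w),f^n(w'))$ have a bounded subsequence, then $w=w'$.
\end{cor}
\begin{proof}
Let $(t_n)$ be the itinerary. Choose $n_k\to\infty$ such that $f^{n_k}(w)\to p$, $f^{n_k}(w')\to p'$, and all maps $\Psi_k=\psi_{t_0}\circ\dots\circ\psi_{t_{n_k-1}}$ are defined on the same half-plane $H$. Given $\eps>0$, Theorem \ref{thm_stable} and Proposition \ref{prop_periodic} provide $\delta>0$ such that the images of $\Sigma_\delta(p)\cap H$ and $\Sigma_\delta(p')\cap H$ under every $\Psi_k$ have diameter less than $\eps$. Pick points $\zeta$ and $\zeta'$ in these two sets. For large $k$,
\[
\dist(\Psi_k(\zeta),w)\le\eps\quad\text{and}\quad\dist(\Psi_k(\zeta'),w')\le\eps.
\]
The $\Psi_k$ take values in a half-plane, so they form a normal family. A non-constant limit would give a non-constant limit function of the iterates on some disc, and hence a Siegel disc. So all limits are constant, and $\dist(w,w')\le2\eps$.
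\end{proof}

\section{The semiconjugacy}\label{sec_model}

Fix $0<\lambda\le1/R$ and put $g(z)=f(\lambda z)$. By \eqref{eq_EL}, $g$ maps $\overline{D(0,R)}$ into $D(0,R)$. So $g$ is of disjoint type, and $J(g)$ is the set of points whose orbits avoid $D(0,R)$; see \cite{R09}.

\begin{lemma}[Coarse contraction]\label{lem_contract}
There is $C_0$ with the following property. Let $t$ be a tile, and let $a,b\in\overline{f(t)}$ each belong to $J$ or have modulus at least $R$. Then
\[
\dist(\psi_t(a),\psi_t(b))\le\tfrac12\dist(a,b)+C_0.
\]
If $|a|,|b|\ge R$, then the constant $C_0$ can be omitted.
\end{lemma}
\begin{proof}
If $|a|,|b|\ge R$, then a shortest path from $a$ to $b$ stays in $\overline{f(t)}\setminus D(0,R)$, and \eqref{eq_EL} applies along it. Let $\zeta$ be the point $\pm iR$ in $f(t)$. It remains to bound $\dist(\psi_t(a),\psi_t(\zeta))$ for $a\in J\cap\overline{D(0,R)}$, uniformly in $t$. Cover $J\cap[-R,R]$ by finitely many small discs. By Lemma \ref{lem_three}(a), the corresponding half-discs have images of bounded diameter. So we only need to consider $a$ in a fixed compact subset of $f(t)$. There the bound follows from Koebe's theorem, because $t$ omits $0$.
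\end{proof}

We say that $(z,\s)\in J(g)_\pm$ \emph{shadows} $w\in J$ if $\s$ is an itinerary of $w$ and the \emph{error} $\sup_n\dist(g^n(z),f^n(w))$ is finite.

\begin{prop}[Shadowing]\label{prop_shadow}
There is $\Delta>0$ such that the following hold, with error at most $\Delta$.
\begin{enumerate}[label=(\alph*)]
\item Every $(z,\s)\in J(g)_\pm$ shadows exactly one $w\in J$.
\item For every $w\in J$ and every itinerary $\s$ of $w$, there is exactly one $z$ such that $(z,\s)\in J(g)_\pm$ shadows $w$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\Delta\ge2(C_0+\log(1/\lambda))+\pi+1+\log R$. Write $\s=(t_n)$, and let $H_n$ be the closed half-plane containing $t_n$.

For (a), let $z_n=g^n(z)$, so that $\psi_{t_n}(z_{n+1})=\lambda z_n$. Put
\[
X_n=\{w\in J\cap H_n:\dist(w,z_n)\le\Delta\}.
\]
Since the Fatou components are simply connected, $J$ meets every circle $|w|=r\ge R$. By symmetry, the compact set $X_n$ is non-empty. Lemma \ref{lem_contract} gives $\psi_{t_n}(X_{n+1})\subset X_n\cap\overline{t_n}$. So the sets $\psi_{t_0}\circ\dots\circ\psi_{t_{n-1}}(X_n)$ are nested, and any point in their intersection is shadowed with error at most $\Delta$.

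Suppose that $w$ and $w'$ are both shadowed. If $z_n\not\to\infty$, then $w=w'$ by Corollary \ref{cor_itin}. If $z_n\to\infty$, then by Lemma \ref{lem_contract} the bounded sequence $\dist(f^n(w),f^n(w'))$ eventually at least doubles at each step. So it eventually vanishes, and $w=w'$ by \eqref{eq_inj}.

For (b), use the non-empty compact sets
\[
X_n'=\{z\in H_n:|z|\ge R,\ \dist(z,f^n(w))\le\Delta\}.
\]
By \eqref{eq_EL} and Lemma \ref{lem_contract}, $\lambda^{-1}\psi_{t_n}$ maps $X'_{n+1}$ into $X_n'$, which gives existence as before. These maps at least halve distances outside $D(0,R)$, which gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_model}]
Let $\varphi(z,\s)$ be the point shadowed by $(z,\s)$. Then (a) holds, and uniqueness gives $f\circ\varphi=\varphi\circ\tilde g$. If $(z_k,\s_k)\to(z,\s)$, then the points $\varphi(z_k,\s_k)$ are bounded, and each of their limit points is shadowed by $(z,\s)$. So $\varphi$ is continuous.

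By Proposition \ref{prop_shadow}(b), the preimages of $w$ correspond bijectively to its itineraries. If the orbit of $w$ avoids $\R$, there is exactly one. Otherwise, for large $n$, exactly $2\deg(f^n,w)$ components of $f^{-n}(\C\setminus\R)$ have $w$ on their boundary. The itineraries correspond to the nested sequences of such components. This gives the formula in (b), and shows that $\varphi$ is surjective.

Finally, an orbit in $J$ contains at most one non-real critical point, because critical values are real. It contains at most two real points outside $f^2(\R)$. By Lemma \ref{lem_real}, only finitely many critical points lie in $f^2(\R)$, and the orbit visits each of them at most once. Since the local degrees on $J$ are bounded, so is the product.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_iff}]
If $J$ contains no asymptotic value, then Theorem \ref{thm_model} applies. Conversely, suppose that $a\in J$ is an asymptotic value and that $\varphi$ exists. Since $S(f)$ is finite, there is a logarithmic singularity over $a$. So there is a tile $t$ with $f(t)=\Hh^+$ such that $\psi_t(\zeta)\to\infty$ as $\zeta\to a$.

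The non-real points of $J$ are dense in $J$, as they include the backward orbit of any non-real point of $J$. So we can choose $w_k\in J\cap\Hh^+$ with $w_k\to a$. Write $w_k=\varphi(z_k,\s_k)$. By (a), the $z_k$ are bounded, and hence so are the points $z_k'=\lambda^{-1}\psi_t(z_k)$. But $(z_k',t\s_k)\in J(g)_\pm$ is mapped by $\varphi$ to $\psi_t(w_k)$, which tends to infinity. This contradicts (a).
\end{proof}

\section{Landing of rays}\label{sec_rays}

Let $f$ be as in Theorem \ref{thm_landing}. By \cite{BJR}, $J(g)$ is a Cantor bouquet. Each of its components is a \emph{hair}, that is, an arc to infinity consisting of a dynamic ray of $g$ and its endpoint; see \cite[\S3]{PS}. This is all that we use, so the proof applies to every $f\in\B_\R$ with uniformly bounded criticality in the class $\mathcal{CB}$ of \cite{PS}.

\begin{proof}[Proof of Theorem \ref{thm_landing}]
A hair that meets $\R$ is invariant under complex conjugation, and is therefore real. Since $J(g)$ contains no critical points, it follows that if $(z,\s)\in J(g)_\pm$ and $h$ is the hair through $z$, then $h\times\{\s\}\subset J(g)_\pm$. By Proposition \ref{prop_shadow}(b), $\varphi$ is injective on this set, and by \eqref{eq_inj} all iterates are injective on its image. By Theorem \ref{thm_model}(a), the image is an arc to infinity, every proper tail of which is a ray tail. Thus each of its points lies on a dynamic ray or is a landing point. As $\varphi$ is surjective, this proves the second claim.

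Now let $\gamma$ be any dynamic ray. Suppose first that no point of $\gamma$ is ever mapped to $\R$. Then all its points have the same itinerary $\s$. On the part of $J(g)_\pm$ with itinerary $\s$, the map $\varphi$ is continuous, injective and proper. So $\gamma$ is the image of an injective curve that tends to infinity in a hair. Such a curve converges at its other end, and hence $\gamma$ lands.

Suppose next that some point of $\gamma$ is eventually real. We make three observations.

\emph{(1) Every tail of $\gamma$ is eventually real.} By \cite[Theorem 1.1]{R09}, for large $R'$ the set $X=\{z:|f^n(z)|\ge R'\text{ for all }n\geq0\}$ is homeomorphic to a subset of $J(g)$. So it contains no triod. Every sufficiently long tail of $\gamma$ has an iterate $\alpha\subset X$ that meets $\R$. Suppose that $\alpha$ leaves $\R$ at a point $x$. A non-real subarc of $\alpha$ ending at $x$, its conjugate, and the real half-line from $x$ outwards would then form a triod in $X$.

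\emph{(2) The set of $t$ for which $f^n(\gamma(t))$ is real is connected.} Otherwise, a subarc of $f^n(\gamma)$ and a real segment would form a Jordan curve. By (1), some iterate would be real on this curve, contradicting the maximum principle.

\emph{(3) There is $R_2$ such that no interval in $I(f)$ on which $f$ is injective contains $[-R_2,R_2]$.} Otherwise $\R\subset I(f)$ and $f$ is monotone on $\R$. A finite limit of $f$ at an end of $\R$ would be an asymptotic value in $J$. So $f$ is unbounded at both ends, and by \eqref{eq_EL} it has a real fixed point. This is a contradiction.

By Lemma \ref{lem_three}(a), it suffices to show that some $f^n\circ\gamma$ converges to a point of $J$ as $t\to0$. If some $f^n(\gamma)$ is real, this follows from monotonicity and (3). Otherwise, by (1) and (2), for each $n\geq n_0$ there is $\tau_n>0$ such that $f^n(\gamma(t))$ is real exactly for $t\ge\tau_n$. Moreover, $\tau_n$ decreases to $0$. Put
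\[
c_n=f^n(\gamma(\tau_n))\quad\text{and}\quad E_n=f^n(\gamma((0,\tau_n))).
\]
The point $c_n$ is the endpoint of a real ray tail. Its orbit contains a critical point, since $f^n\circ\gamma$ leaves $\R$ at $c_n$, while a later iterate is real near $\tau_n$. So $c_n$ cannot be far out towards the end of $\R$ to which this tail tends. By (3), it cannot be far out towards the other end either. Thus the $c_n$ are bounded.

The curve $E_n$ starts at $c_n$ and consists of two parts. The first is a lift of the bounded real segment in $J$ from $f(c_n)$ to $c_{n+1}$. By Lemma \ref{lem_three}(a), its diameter is at most a constant $C$. The second is $\psi_{t_n}(E_{n+1})$, for some tile $t_n$. Lemma \ref{lem_contract} gives
\[
\dist(\psi_{t_n}(w),c_n)\le C+C_0+\tfrac12\dist(w,c_{n+1})\quad\text{for }w\in E_{n+1}.
\]
Each point of $E_n$ is mapped into the first part of some $E_m$. Hence $E_n$ lies within distance $2(C+C_0)$ of $c_n$. So $f^{n_0}\circ\gamma$ is bounded as $t\to0$, and all its limit points have bounded orbits and the itinerary $(t_n)_{n\ge n_0}$. By Corollary \ref{cor_itin}, there is only one limit point, and so $\gamma$ lands.
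\end{proof}

\end{document}
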